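\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cg}{c_{\mathrm{g}}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caQ}{\mathcal{Q}}
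\newcommand{\caR}{\mathcal{R}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\caW}{\mathcal{W}}

\begin{document}

\begin{center}
{\Large\bf Drift and anchoring of Archimedean spiral waves}\\[3mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
\noindent
We study the response of spiral waves in planar reaction-diffusion systems to perturbations that break Euclidean symmetry. For spectrally stable Archimedean spirals and arbitrary bounded perturbations of size $\eps$, we prove that position and phase obey the response-function equations of motion, with error $\caO(\eps)$, on time intervals of length $L/\eps$ for any $L$. We also prove that zeros of the averaged drift field anchor time-periodic spirals at localized inhomogeneities, and that uniform advection produces spirals that drift for all time. In place of a spectral gap, which these spirals do not have, we use a farfield ansatz with modulated phase and wave vector. A Liouville theorem in Bloch wave space yields large-scale regularity of the phase, and from it a comparison principle for systems that have no maximum principle.
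\end{abstract}

\section{Introduction}

Rotating spiral waves organize the dynamics of many excitable and oscillatory media. Although a spiral fills the entire medium, it reacts to perturbations much like a particle located at its core. It drifts when the Belousov--Zhabotinsky reaction is illuminated at the rotation frequency \cite{ADM} or exposed to an electric field \cite{SSM}, and in cardiac tissue it drifts and anchors at small heterogeneities \cite{Dav}. The standard models are reaction-diffusion systems
\begin{equation}\label{e:rd}
u_t=D\Delta u+f(u),\qquad x\in\R^2,\ u\in\R^N,
\end{equation}
with positive diagonal $D$ and smooth $f$, and their perturbations
\begin{equation}\label{e:pert}
u_t=D\Delta u+f(u)+\eps g(x,t,u,\nabla u).
\end{equation}

A formal theory of drift goes back to Keener \cite{Kee} and to Biktashev and Holden \cite{BH}. It predicts that the velocity of the core is obtained by integrating $\eps g$ against adjoint neutral modes, called response functions. Computations show that these functions are localized \cite{BB} and that the predicted velocities match simulations \cite{BBBF}.

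Rigorous results on drift and anchoring, such as those of LeBlanc and Wulff \cite{LW}, rest on the center-manifold reduction of Sandstede, Scheel, and Wulff \cite{SSW}. That reduction requires a spectral gap. The spirals seen in experiments are Archimedean, that is, asymptotic to periodic wave trains, and their essential spectrum touches the imaginary axis at each of the neutral eigenvalues. For such spirals, Sandstede and Scheel \cite{SS} proved robustness under changes of parameters that preserve rotational symmetry. They also proved exponential localization of the response functions, which explains particle-like behavior on the linear level. In one space dimension, nonlinear results are available for sources \cite{BNSZ} and for modulations of wave trains \cite{DSSS,dR,AdR}. To our knowledge, neither the drift law nor the existence of anchored or drifting spirals has been established for Archimedean spirals once rotational symmetry is broken. We prove both here.

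The obstacle lies in the far field. Weights that allow exponential growth restore the spectral gap, but the nonlinearity is not small in such spaces. The perturbation of the spiral is not uniformly small either. By the time the core has moved a distance of order one, the phase of the emitted waves has changed by an amount of order one. For an anchored spiral, the wavenumber changes and the phase correction grows linearly in $|x|$. One has to show that these deformations never destroy the wave trains.

Our approach adapts the idea that Scheel and Wu \cite{SW} used for the pinning of Swift--Hohenberg stripes. They reduce the linearization at a periodic pattern to an effective Laplacian, identify the obstructions to inverting it as pseudo-harmonic polynomials of degree at most one, and remove these by modulating phase and wave vector of the exact pattern. A dummy term then isolates a Melnikov condition. We apply the parabolic version of this reduction on every length scale. This turns it into an improvement-of-flatness argument in the spirit of Avellaneda and Lin \cite{AL} and Savin \cite{Sav}, which we carry out with Simon's blow-up method \cite{Sim}. The phase then solves a monotone discretization of a viscous eikonal equation, with errors that are integrable along rays, and can be compared with barriers as in \cite{BS}. We couple the resulting uniform bounds to weighted bounds near the core, a use of two norms familiar from \cite{PW}.

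\paragraph{Setup and main results.}
We write $\T=\R/2\pi\Z$ and use polar coordinates $(r,\vartheta)$. The three hypotheses below describe a spectrally stable spiral in the framework of \cite{SS}.

\begin{hypothesis}[Diffusively stable, outgoing wave trains]\label{h:1}
Equation \eqref{e:rd} has a solution $W_*(k_*x_1-\omega_*t)$ with $k_*>0$, $\omega_*\neq0$, and $W_*$ of minimal period $2\pi$. For $|\nu_1|\le k_*/2$ and $\nu_2\in\R$, the operators
\[
D\big((k_*\partial_\xi+\rmi\nu_1)^2-\nu_2^2\big)+\omega_*\partial_\xi+f'(W_*)\quad\text{on }L^2(\T)
\]
have spectrum in $\mathrm{Re}\,\lambda<0$, except for an algebraically simple eigenvalue $\lambda=0$ at $\nu=0$. Its continuation satisfies
\[
\lambda(\nu)=-\rmi\cg\nu_1-d_\|\nu_1^2-d_\perp\nu_2^2+\caO(|\nu|^3),\qquad \cg,d_\|,d_\perp>0.
\]
\end{hypothesis}

\begin{hypothesis}[Archimedean spiral]\label{h:2}
Equation \eqref{e:rd} has a solution $U(x,t)=u_*(r,\vartheta-\omega_*t)$ with
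\[
U=W_*(\Psi_*)+\caO(1/r),\qquad \Psi_*=k_*r+\frac{k_*d_\perp}{\cg}\log r+\vartheta-\omega_*t .
\]
\end{hypothesis}

This is the farfield expansion derived in \cite{SS}. Set $T=2\pi/|\omega_*|$, and let $X_\eta$ be the closure of $C_0^\infty(\R^2)$ in the norm $\|v\|_\eta=\sup\rme^{-\eta|x|}|v(x)|$. In the corotating frame, the linearization at $U$ defines a strongly continuous semigroup on $X_\eta$ with generator $\caL_*=D\Delta+\omega_*\partial_\vartheta+f'(u_*)$. Symmetry forces the eigenvalues $0$ and $\pm\rmi\omega_*$.

\begin{hypothesis}[Point spectrum]\label{h:3}
For all small $\eta>0$, the only eigenvalues of $\caL_*$ on $X_\eta$ with $\mathrm{Re}\,\lambda\ge0$ are $0$ and $\pm\rmi\omega_*$, and they are algebraically simple.
\end{hypothesis}

It suffices to check this in the larger space $\rme^{2\eta|x|}L^2$; see \cite{Bar,SS} for computed spectra. For $Y=(\sigma,X)\in\R\times\R^2$, a subscript $Y$ denotes a shift, as in $U_Y(x,t)=U(x-X,t-\sigma)$. The neutral modes are
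\[
V_0=-\partial_tU,\qquad V_1=-\partial_{x_1}U,\qquad V_2=-\partial_{x_2}U.
\]
The \emph{response functions} $Z=(Z_0,Z_1,Z_2)$ are the exponentially localized, $T$-periodic solutions of
\begin{equation}\label{e:adj}
-\partial_tZ_j=D\Delta Z_j+f'(U)^{\mathsf T}Z_j,\qquad \langle Z_i,V_j\rangle:=\int_{\R^2}Z_i\cdot V_j\,\rmd x=\delta_{ij};
\end{equation}
see Proposition \ref{p:lin}. The equations of motion predicted in \cite{BH} are
\begin{equation}\label{e:ode}
\dot Y=\eps\,\caG(t,Y),\qquad \caG(t,Y):=\big\langle Z_Y(\cdot,t),\,g(\cdot,t,U_Y,\nabla U_Y)\big\rangle\in\R^3 .
\end{equation}

\begin{theorem}[Drift law]\label{t:drift}
Assume Hypotheses \ref{h:1}--\ref{h:3}. Let $g$ be continuous and, on bounded sets of $(u,\nabla u)$, bounded and Lipschitz in $(u,\nabla u)$, uniformly in $(x,t)$. Fix $\eta>0$ small and $L>0$ arbitrary. Then there are $C,R,\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. Every solution of \eqref{e:pert} with $\|u(\cdot,0)-U(\cdot,0)\|_{C^1}\le\eps$ exists for $0\le t\le L/\eps$, and on this interval
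\begin{equation}\label{e:main}
|u(x,t)-U(x-X(t),t-\sigma(t))|\le C\eps\,\rme^{\eta|x|},
\end{equation}
where $Y=(\sigma,X)$ solves \eqref{e:ode} with $Y(0)=0$. Moreover, there is a continuous function $\varphi$ with $|\varphi|\le C$ such that
\begin{equation}\label{e:mainfar}
|u-W_*(\Psi_*+\varphi)|\le C(r^{-1/2}+\eps^{1/2})\qquad\text{for }r\ge R .
\end{equation}
\end{theorem}

The perturbation need not be localized, periodic, or slowly varying, and the spiral may travel any fixed number of wavelengths. Estimate \eqref{e:mainfar} shows that no other defects appear in the meantime.

Our second result gives solutions for all time. We consider
\begin{equation}\label{e:gaut}
g=B^0\cdot\nabla u+g_0(x,u),\qquad |g_0(x,u)|+|\partial_ug_0(x,u)|\le C(1+|x|)^{-1-2\gamma}
\end{equation}
for bounded $u$, where $\gamma>0$, $g_0$ is smooth, and $B^0\cdot\nabla=B^0_1\partial_{x_1}+B^0_2\partial_{x_2}$ has constant matrix coefficients. The first term models an electric field. The time average of $\caG$ is the Melnikov function
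\[
M_j(X)=\frac1T\int_0^T\big\langle Z_j,\,B^0\cdot\nabla U+g_0(\cdot+X,U)\big\rangle\,\rmd t,\qquad j=0,1,2,
\]
and we call $\underline M=(M_1,M_2)$ the drift field.

\begin{theorem}[Anchoring and steady drift]\label{t:pin}
Assume Hypotheses \ref{h:1}--\ref{h:3} and \eqref{e:gaut}, and fix $\eta>0$ small.
\begin{enumerate}
\item[(i)] Suppose that $\underline M$ has nonzero Brouwer degree on a bounded open set $O\subset\R^2$. Then, for small $\eps>0$, equation \eqref{e:pert} has a solution $u_\eps(x-X_\eps,t)$ with $X_\eps\in O$ and $\underline M(X_\eps)=\caO(\eps)$. In particular, every nondegenerate zero $X_*$ of $\underline M$ gives such a solution with $X_\eps=X_*+\caO(\eps)$.
\item[(ii)] Suppose that $g_0=0$, so that the $M_j$ are constants. Then, for small $\eps>0$, equation \eqref{e:pert} has a solution $u_\eps(x-c_\eps t,t)$ with $c_\eps=\eps\underline M+\caO(\eps^2)$.
\end{enumerate}
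In both cases $u_\eps$ is bounded and periodic in $t$ with frequency $\omega_\eps=\omega_*(1-\eps M_0)+\caO(\eps^2)$, where $M_0=M_0(X_\eps)$ in case (i), and
\[
\|u_\eps(\cdot,t)-U(\cdot,\omega_\eps t/\omega_*)\|_\eta\le C\eps .
\]
As $r\to\infty$,
\begin{equation}\label{e:pinfar}
u_\eps=W\big(h(x)+a(\vartheta)\log r+\vartheta-\omega_\eps t+\varphi;\nabla h(x)\big)+\caO(r^{-1/2}),
\end{equation}
with $\varphi$ bounded and continuous. Here $W(\cdot\,;k)$ are the wave trains of the homogeneous equation at infinity, in the frame of the spiral, $h$ is the support function of the curve of wave vectors with frequency $\omega_\eps$, and $a$ is given in \eqref{e:Psip}.
\end{theorem}

\begin{remark}[Resonant drift]
By rotational symmetry, $Z_1+\rmi Z_2=\rme^{\rmi\omega_*t}\zeta(r,\vartheta-\omega_*t)$, and $Z_0$ rotates rigidly. For spatially uniform forcing $g=\cos(\omega_*t)g_1(u)$, Theorem \ref{t:drift} therefore gives the straight-line drift
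\[
X_1+\rmi X_2=\frac{\eps t}{2}\int_{\R^2}\zeta\cdot g_1(u_*)\,\rmd x+\caO(\eps),\qquad 0\le t\le L/\eps .
\]
\end{remark}

\paragraph{Outline.} Section \ref{s:2} collects properties of planar wave trains, and Section \ref{s:3} treats the linearization at the spiral. Section \ref{s:4} contains the farfield theory. We prove Theorem \ref{t:drift} in Section \ref{s:5} and Theorem \ref{t:pin} in Section \ref{s:6}, and end with a short discussion.

\section{Wave trains, Bloch waves, and the effective heat kernel}\label{s:2}

All solutions below will satisfy $|u|\le\sup|U|+1$, so we may assume that $f$ has compact support. We write $z=(x,t)$, and $\|\cdot\|_Q$ for the supremum norm on a set $Q$. In the far field we work with
\begin{equation}\label{e:F}
u_t=D\Delta u+B\cdot\nabla u+f(u)+F(x,t),
\end{equation}
where $B=(B_1,B_2)$ is a pair of small constant matrices and $F$ is bounded and measurable.

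\subsection{Bloch wave decomposition and pseudo-caloric polynomials}

Wave trains of \eqref{e:F} with $F=0$ solve
\begin{equation}\label{e:prof}
|k|^2DW''+(\omega+k\cdot B)W'+f(W)=0\quad\text{on }\T .
\end{equation}
Since $\lambda=0$ is simple, the implicit function theorem gives a smooth family $W(\xi;k)$, $\omega(k)$ for small $B$ and for $k$ in a neighborhood of a thin closed annulus $\caK$ around $|k|=k_*$. For $B=0$ it depends only on $|k|$. We suppress $B$ from the notation, and all constants are uniform in $k$ and $B$. Let $\caK_0$ be the annulus of half the width. An \emph{affine phase} is a function
\[
\ell(z)=\xi_0+k\cdot x-\omega(k)t,\qquad k\in\caK,
\]
and $\caW_\ell:=W(\ell;k)$ is the corresponding exact solution. The linearization
\begin{equation}\label{e:linwt}
v_t=D\Delta v+B\cdot\nabla v+f'(\caW_\ell)v
\end{equation}
has the Bloch operators
\[
\widehat\caL(\nu)=D(k\partial_\xi+\rmi\nu)^2+B\cdot(k\partial_\xi+\rmi\nu)+\omega\partial_\xi+f'(W),\qquad |\nu\cdot k|\le|k|^2/2 .
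\]
Near $\nu=0$ there is an analytic simple eigenvalue $\lambda(\nu)$, with eigenfunction $w(\xi;\nu)$ and adjoint eigenfunction $w_\ad(\xi;\nu)$. We normalize so that $w(\cdot\,;0)=W'$ and $w_\ad\cdot w$ has mean one, and write $W_\ad=w_\ad(\cdot\,;0)$. Comparing the $k_j$-derivative of \eqref{e:prof} with the $\nu_j$-derivative of the eigenvalue problem gives, after multiplying $w$ by a scalar function of $\nu$,
\begin{equation}\label{e:exp}
\lambda(\nu)=-\rmi c\cdot\nu-\nu\cdot A\nu+\caO(|\nu|^3),\qquad c=c(k):=\nabla\omega(k),\qquad \partial_{\nu_j}w(\cdot\,;0)=\rmi\,\partial_{k_j}W .
\end{equation}
The symmetric matrix $A=A(k)$ is real because $\lambda(-\nu)=\overline{\lambda(\nu)}$. By Hypothesis \ref{h:1}, isotropy, and continuity, $A$ is positive definite and all other spectrum lies in $\mathrm{Re}\,\lambda<0$. Let $\Gamma_\tau$ be the heat kernel of the effective Laplacian $A:\nabla^2$.

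\begin{lemma}\label{l:green}
Let $G(z,z')$ be the Green's function of \eqref{e:linwt}, and set $\tau=t-t'$, $y=x-x'-c\tau$. Then
\begin{align}
|G(z,z')|&\le C\tau^{-1}\rme^{-|y|/\sqrt\tau}&&\text{for }\tau>0,\label{e:G1}\\
\big|G(z,z')-\Gamma_\tau(y)\,W'(\ell(z))\,W_\ad(\ell(z'))^{\mathsf T}\big|&\le C\tau^{-3/2}\rme^{-|y|/\sqrt\tau}&&\text{for }\tau\ge1.\label{e:G2}
\end{align}
\end{lemma}

\begin{proof}
The method is standard in diffusive stability; compare \cite{Sch,dR}. For bounded $\tau$, both claims follow from Gaussian bounds for parabolic systems. Let $\tau$ be large, and let $\widehat G_\tau(\xi,\xi';\nu)$ be the kernel of $\rme^{\tau\widehat\caL(\nu)}$ with respect to $\rmd\xi'/2\pi$. The Bloch decomposition reads
\begin{equation}\label{e:bloch}
G(z,z')=\frac1{(2\pi)^2}\int_{|\nu\cdot k|\le|k|^2/2}\rme^{\rmi\nu\cdot(x-x')}\,\widehat G_\tau(\ell(z),\ell(z');\nu)\,\rmd\nu .
\end{equation}
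The integrand is entire in $\nu$. It is invariant under $\nu\mapsto\nu+k$, because $\widehat\caL(\nu+k)=\rme^{-\rmi\xi}(\widehat\caL(\nu)-\rmi\omega)\rme^{\rmi\xi}$. For a small fixed $\nu_0$ and $\zeta=\nu+\rmi\mu$ with $\mu$ sufficiently small,
\[
\widehat G_\tau(\xi,\xi';\zeta)=\mathbf 1_{|\nu|\le\nu_0}\,\rme^{\lambda(\zeta)\tau}w(\xi;\zeta)w_\ad(\xi';\zeta)^{\mathsf T}+\caO\big(\rme^{-(1+|\nu|^2)\tau/C}\big).
\]
In the operator norm of $L^2$, this is the spectral decomposition of a compact family of sectorial operators if $\nu$ is bounded, and an energy estimate if $\nu$ is large. Smoothing during the first and last unit of time makes the bound pointwise.

Shift the contour in \eqref{e:bloch} by $\rmi\mu$, where $|\mu|=\tau^{-1/2}$ and $\mu\cdot y=|y|/\sqrt\tau$. The remainder contributes $\caO(\rme^{-|y|/\sqrt\tau+C\sqrt\tau-\tau/C})$. By \eqref{e:exp}, the critical part of the integrand differs from $\rme^{\rmi\zeta\cdot y-\tau\zeta\cdot A\zeta}\,W'W_\ad^{\mathsf T}$ by at most
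\[
C(|\zeta|+\tau|\zeta|^3)\,\rme^{-|y|/\sqrt\tau-\tau|\nu|^2/C}.
\]
Integration gives \eqref{e:G2}, and hence \eqref{e:G1}.
\end{proof}

The derivatives of $\caW_\ell$ with respect to $\xi_0$ and $k_j$ are
\[
H_0=W'(\ell),\qquad H_j=(x_j-c_jt)W'(\ell)+(\partial_{k_j}W)(\ell),\quad j=1,2 .
\]
They are the parabolic counterparts of the pseudo-harmonic polynomials in \cite{SW}. They are linearly independent on the box
\[
P:=\{|x|\le r_0,\ -1\le t\le0\},\qquad r_0:=8\pi/k_* .
\]
Indeed, suppose that $\sum b_jH_j=0$ on $P$. Subtracting the values at $x$ and $x+h$, for $h\perp k$ and for $h=2\pi k/|k|^2$, gives $b_1=b_2=0$, and then $b_0=0$.

\begin{lemma}[Liouville theorem]\label{l:liou}
Let $v$ solve \eqref{e:linwt} for $t\le0$, with $|v|\le C(1+|x-ct|+|t|^{1/2})^{7/4}$. Then $v\in\mathrm{span}\{H_0,H_1,H_2\}$.
\end{lemma}

\begin{proof}
Let $z$ range over a compact subset of $\{t\le0\}$ containing $P$. Take $z'=(x',-\tau)$ with $\tau$ large, set $y=-x'-c\tau$, and shift the contour as before. The critical part of \eqref{e:bloch} depends on $z$ only through the Bloch wave
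\[
\rme^{\rmi\zeta\cdot x+\lambda(\zeta)t}w(\ell(z);\zeta)=H_0(z)+\rmi\zeta_1H_1(z)+\rmi\zeta_2H_2(z)+\caO(|\zeta|^2).
\]
Thus the columns of $G(\cdot,z')$ lie in the span of the $H_j$ up to an error $\caO(\tau^{-2}\rme^{-|y|/\sqrt\tau})$. Since $v(z)=\int G(z,z')v(z')\,\rmd x'$, the distance of $v$ from this span is $\caO(\tau^{-1+7/8})$ on the compact set. Now let $\tau\to\infty$.
\end{proof}

\subsection{Local phase and local wave vector}

The map $(\xi_0,k)\mapsto\caW_\ell|_P\in L^2(P)$, with $\xi_0\in\T$, is an immersion, since the $H_j$ are independent. It is also injective. If $\caW_\ell=\caW_{\ell'}$ on $P$, then $(k,\omega)$ and $(k',\omega')$ are parallel, with a positive factor because $\omega$ and $\omega'$ have the same sign. The two waves then solve the same traveling-wave equation and so agree everywhere. Their profiles have minimal period $2\pi$, being close to $W_*$, and therefore $\ell-\ell'\in2\pi\Z$.

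The nearest-point projection onto this embedded manifold is Lipschitz near the image of $\T\times\caK$. Applying it to $u(z+\cdot)|_P$ defines the \emph{local phase} $\psi(z)\in\T$ and the \emph{local wave vector} $q(z)$ of a continuous function $u$. Both are continuous in $z$. Let $\ell_z$ be the affine phase with wave vector $q(z)$ and $\ell_z(z)=\psi(z)$. The projection fixes wave trains, and so we obtain the following.

\begin{lemma}\label{l:phase}
There is $\delta_0>0$ such that $\psi(z)$ and $q(z)$ are defined whenever $\|u-\caW_\ell\|_{z+P}\le\delta_0$ for an affine phase $\ell$. If $k$ is the wave vector of $\ell$, then
\[
\mathrm{dist}_\T(\psi(z),\ell(z))+|q(z)-k|+\|u-\caW_{\ell_z}\|_{z+P}\le C\|u-\caW_\ell\|_{z+P} .
\]
\end{lemma}

We take $\delta_0$ so small that $C\delta_0<1$. On convex sets we lift $\psi$ to a continuous real function, and adjust affine phases by multiples of $2\pi$ accordingly.

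\section{Decay properties of the linearization at spirals}\label{s:3}

Outward transport gives decay in $X_\eta$ far from the core. We state this in a form that allows for perturbed coefficients.

\begin{lemma}\label{l:out}
For each small $\eta>0$ there is $C_\eta$ with the following property. Let $B_i\to0$, $|x_i|\to\infty$, $x_i/|x_i|\to\mathbf n$, and $t_i\to t_*>0$. Let $\caV_i$ be uniformly bounded matrix functions with $\caV_i(x_i+\cdot,\cdot)\to f'(\caW_\ell)$ locally uniformly, where $\caW_\ell$ is a wave train of \eqref{e:rd} with wave vector $k_*\mathbf n$. Suppose that $v_i$ solves $v_t=D\Delta v+B_i\cdot\nabla v+\caV_iv$ outside a fixed disk, that $\|v_i(0)\|_\eta\le1$, and that $\|v_i(t)\|_\eta$ is uniformly bounded for $0\le t\le t_i$. Then
\[
\limsup_{i\to\infty}\ \rme^{-\eta|x_i|}|v_i(x_i,t_i)|\le C_\eta\rme^{-t_*/C_\eta}.
\]
\end{lemma}

\begin{proof}
The functions $\rme^{-\eta|x_i|}v_i(x_i+x,t)$ are bounded by $C\rme^{\eta|x|}$. By interior estimates, subsequences converge locally uniformly for $t>0$ to solutions of \eqref{e:linwt}. The initial values of these limits are attained weakly and are bounded by $\rme^{\eta\mathbf n\cdot x}$. Since $c=\cg\mathbf n$, estimate \eqref{e:G1} gives
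\[
\int|G(z,z')|\,\rme^{\eta\mathbf n\cdot x'}\,\rmd x'\le C\rme^{-\eta\cg\tau}\rme^{\eta\mathbf n\cdot x}\qquad\text{for }0<\tau\le(2\eta)^{-2}.
\]
At $\tau=(2\eta)^{-2}$ the prefactor is less than $1/2$ if $\eta$ is small. Iteration proves the claim.
\end{proof}

Let $\Phi(t,t')$ be the evolution operator of $v_t=D\Delta v+f'(U)v$.

\begin{proposition}\label{p:lin}
There are smooth $T$-periodic solutions $Z_j$ of \eqref{e:adj} such that, for all small $\eta>0$, the $Z_j$ and their derivatives are bounded in $L^1(\rme^{2\eta|x|}\rmd x)$, and the projections $\caP(t)=\sum_jV_j(t)\langle Z_j(t),\cdot\rangle$ satisfy
\[
\|(1-\caP(t))\Phi(t,t')\|_{X_\eta\to X_\eta}\le C_\eta\rme^{-(t-t')/C_\eta},\qquad t\ge t'.
\]
\end{proposition}

\begin{proof}
Choose $n$ so that the bound in Lemma \ref{l:out} is at most $1/4$ for $t_*=nT$. Let $\chi$ be a cutoff function equal to one on a large disk. By the lemma and Hypothesis \ref{h:2}, $(1-\chi)\Phi(nT,0)$ has norm at most $1/2$, while $\chi\Phi(nT,0)$ is compact. Thus $\Phi(T,0)=\rme^{T\caL_*}$ has essential spectral radius less than one.

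The spectral subspace for multipliers of modulus at least one is therefore finite-dimensional. It is invariant under $\rme^{t\caL_*}$, so it is spanned by generalized eigenfunctions of $\caL_*$ with $\mathrm{Re}\,\lambda\ge0$. By Hypothesis \ref{h:3}, it is the span of the $V_j(0)$. This gives periodic projections $\caP(t)$ that commute with the evolution, and the decay estimate.

The coefficient functionals $Z_j(t)$ are measures against which $\rme^{\eta|x|}$ is integrable, and they solve \eqref{e:adj} weakly. By interior estimates they are smooth, and their derivatives have the same integrability. They do not depend on $\eta$, since $\caP(0)=\lim_n\Phi(nT,0)$. We may therefore replace $\eta$ by $2\eta$ in the integrability statement.
\end{proof}

We fix such an $\eta$ from now on.

\section{Regularity of the phase and farfield comparison}\label{s:4}

We first show, in Section \ref{s:4.1}, that a sufficiently regular phase solves a discrete eikonal equation. In Section \ref{s:4.2} we use that equation to show that closeness to a wave train already implies the required regularity. Section \ref{s:4.3} contains the comparison principle.

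Given a reference wave vector $k_0\in\caK_0$, set $c=c(k_0)$ and
\[
\Omega(k)=\omega(k)-c\cdot k,\qquad Q_s(z)=\{(x',t'):\ t-s^2\le t'\le t,\ |x'-x-c(t'-t)|\le s\}.
\]
The cylinders $Q_s$ move with the group velocity. The function $\Omega$ is the frequency in that frame, and $|\nabla\Omega(k)|\le C|k-k_0|$. Fix $s_0$ such that $P\subset Q_{s_0/4}(0)$ for every $k_0$.

\begin{definition}
A function $u$ is \emph{$\delta$-flat} at $z_0$ on the scale $\rho$, with wave vector $k_0$, if $\|u-\caW_\ell\|_{Q_\rho(z_0)}\le\delta$ for an affine phase $\ell$ with wave vector $k_0$.

Let $0<\kappa\le\delta_0$ and $S\ge s_0$. A solution of \eqref{e:F} on $Q_{2S}(z_0)$ is \emph{$(\kappa,S)$-regular} at $z_0$, with wave vector $k_0$, if at every $z\in Q_S(z_0)$ the local phase is defined and
\begin{equation}\label{e:reg}
|q(z)-k_0|\le1/S,\qquad \|u-\caW_{\ell_z}\|_{Q_s(z)}\le\kappa(s/S)^{7/4}\quad\text{for }s_0\le s\le S .
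\end{equation}
\end{definition}

For a regular solution and $z\in Q_{S/2}(z_0)$, Lemma \ref{l:phase} gives $|\psi-\ell_z|\le C\kappa(s/S)^{7/4}$ on $Q_{s/2}(z)$. Let also $z'\in Q_{S/2}(z_0)\cap Q_{s/4}(z)$. Comparing $\ell_z$ and $\ell_{z'}$ on $Q_{s/4}(z')$, we find
\begin{equation}\label{e:hol}
|\psi(z')-\ell_z(z')|+s\,|q(z')-q(z)|\le C\kappa(s/S)^{7/4},\qquad s_0\le s\le S .
\end{equation}
Taking $s=s_0$ in \eqref{e:reg} gives
\begin{equation}\label{e:slave}
|u-W(\psi;q)|\le C\kappa S^{-7/4}\quad\text{on }Q_S(z_0).
\end{equation}

\subsection{A discrete eikonal equation}\label{s:4.1}

We use the intermediate time step $\tau=S^{2/3}$. It is long enough for the heat kernel to dominate in \eqref{e:G2}, and short enough for the nonlinearity to be negligible. Let $\widetilde\Gamma$ be the restriction to $|y|\le S/8$ of the kernel $\Gamma_\tau$ belonging to $A(k_0)$, normalized to have mass one. Define
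\[
(\caA\psi)(x,t)=\int\widetilde\Gamma(y)\,\psi(x-c\tau-y,t-\tau)\,\rmd y .
\]
An affine phase with wave vector $k$ satisfies $\ell-\caA\ell+\tau\Omega(k)=0$.

\begin{lemma}\label{l:eik}
If $u$ is $(\kappa,S)$-regular at $z_0=(x_0,t_0)$ and $S$ is large, then
\[
\Big|\frac{(\psi-\caA\psi)(z_0)}{\tau}+\Omega(q(z_0))\Big|\le C\big(\kappa S^{-13/6}+\|F\|\big),
\]
where the norm is taken over $Q_S(z_0)\cap\{t\ge t_0-2\tau\}$.
\end{lemma}

\begin{proof}
Set $\ell=\ell_{z_0}$, $v=u-\caW_\ell$, $\varphi=\psi-\ell$, and $K=\kappa S^{-7/4}$. It suffices to show that
\[
(\caA\varphi)(z_0)=\caO(\mathcal E),\qquad \mathcal E:=K\tau^{3/8}+K^2\tau^{11/4}+\tau\|F\|,
\]
because the first two terms of $\mathcal E$ equal $\tau\kappa S^{-13/6}$ and $\tau\kappa^2S^{-7/3}$.

For $t_0-\tau\le t\le t_0$, write $y=x_0-c(t_0-t)-x$ and $d=\sqrt\tau+|y|$. Then $|v|\le CKd^{7/4}$ for $|y|\le S$. Let $\chi(y)$ be a cutoff function equal to one for $|y|\le S/8$ and supported in $|y|\le S/5$. The function $\chi v$ solves \eqref{e:linwt} with two source terms. The first comes from the nonlinearity and $F$, and is $\caO(K^2d^{7/2}+\|F\|)$. The second is a commutator supported in $|y|\ge S/8$, which is $\caO(\kappa+\|F\|)$ by interior gradient estimates.

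Choose $x_1$ with $|x_1-x_0|\le r_0$ at which $|W'(\ell(\cdot,t_0))|$ is maximal. We evaluate Duhamel's formula on $[t_0-\tau,t_0]$ at $(x_1,t_0)$, where $v=\caO(K)$. Since $|q(z_0)-k_0|\le1/S$ and $\tau\le S$, the kernels in Lemma \ref{l:green} are centered within a bounded distance of $y=0$. For the same reason, replacing the Gaussian in \eqref{e:G2} by the kernel $\Gamma_\tau(y)$ of $A(k_0)$ preserves the error bound. The two sources contribute
\[
\caO(K^2\tau^{11/4}+\tau\|F\|)\quad\text{and}\quad\caO\big(\tau(\kappa+\|F\|)\rme^{-S^{2/3}/C}\big),
\]
and the error in \eqref{e:G2} contributes $\caO(\tau^{-1/2}K\tau^{7/8})$. Hence
\[
\int\chi\,\Gamma_\tau\,W_\ad(\ell)\cdot v\,\rmd y=\caO(\mathcal E)\qquad\text{at }t=t_0-\tau .
\]
On this time slice, \eqref{e:hol} and \eqref{e:slave} give $|\varphi|\le CKd^{7/4}$ and
\[
v=W'(\ell)\varphi+\caO(Kd^{3/4}+K^2d^{7/2}),\qquad |\varphi(x+h)-\varphi(x)|\le CKd^{3/4}\quad\text{for }|h|\le r_0 .
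\]
By the first relation, $\int\chi\Gamma_\tau\varphi\,m(\ell)\,\rmd y=\caO(\mathcal E)$, where $m=W_\ad\cdot W'$. By the second, translating the factor $\chi\Gamma_\tau\varphi$ by $h$ changes this integral by $\caO(K\tau^{3/8})$. Equivalently, we may translate $m(\ell)$. Averaging these translates over one wavelength replaces $m$ by its mean, which is one. Finally, $\chi\Gamma_\tau-\widetilde\Gamma$ is smaller than any power of $1/S$.
\end{proof}

\begin{lemma}\label{l:lim}
Let $S_n\to\infty$ and $J\ge1$. Let $u_n$ be $(\kappa_n,S_n)$-regular, with wave vector $k_n$, at every point of $Q_{JS_n}(0)$. Let $\ell_n$ be affine phases whose wave vectors $k_n'$ satisfy $S_n|k_n'-k_n|\to0$. Suppose that
\[
\varphi_n=\frac{\psi_n-\ell_n}{\kappa_n},\qquad \tilde q_n=\frac{S_n(q_n-k_n')}{\kappa_n},\qquad \bar F_n=\frac{S_n^2\|F_n\|_\infty}{\kappa_n}
\]
are uniformly bounded on $Q_{JS_n}(0)$. Introduce $(y,\tilde t)$ through $x=S_ny+c(k_n)S_n^2\tilde t$ and $t=S_n^2\tilde t$. Then a subsequence of $(\varphi_n,\tilde q_n)$ converges uniformly to a continuous limit $(\varphi,\nabla\varphi)$, and in the sense of distributions
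\[
|\partial_{\tilde t}\varphi-A:\nabla^2\varphi|\le C\big(\bar\kappa|\nabla\varphi|^2+\bar F\big).
\]
Here $A$, $\bar\kappa$, $\bar F$ are the limits of $A(k_n)$, $\kappa_n$, $\bar F_n$, and $C$ depends only on the wave trains.
\end{lemma}

\begin{proof}
Since $\nabla\Omega(k_n)=0$, we have
\begin{equation}\label{e:Om}
S_n^2\kappa_n^{-1}|\Omega(q_n)-\Omega(k_n')|\le C\kappa_n|\tilde q_n|^2+o(1).
\end{equation}
Let $z'$ be no later than $z$ and at rescaled parabolic distance at most $d$ from it, with $s_0/S_n\le d\le1/4$. By \eqref{e:hol} and \eqref{e:Om},
\[
|\varphi_n(z')-\varphi_n(z)-\tilde q_n(z)\cdot(y'-y)|+d\,|\tilde q_n(z')-\tilde q_n(z)|=\caO(d^{7/4}).
\]
The Arzel\`a--Ascoli argument gives convergence and identifies the limit of $\tilde q_n$. The rescaled time step $\tilde\tau=S_n^{-4/3}$ tends to zero. Lemma \ref{l:eik} and \eqref{e:Om} give
\[
\tilde\tau^{-1}|\varphi_n-\caA\varphi_n|\le C(\kappa_n|\tilde q_n|^2+\bar F_n)+o(1).
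\]
Moving $\caA$ onto a test function shows that $\tilde\tau^{-1}(\varphi_n-\caA\varphi_n)\to\partial_{\tilde t}\varphi-A:\nabla^2\varphi$ in distributions.
\end{proof}

\subsection{Flat solutions are regular}\label{s:4.2}

The point of the next result is that $\delta_1$ does not depend on $\rho$.

\begin{proposition}\label{p:reg}
There is $\delta_1\in(0,\delta_0)$ such that the following holds for all $\rho\ge4s_0$. Suppose that $u$ solves \eqref{e:F} on $Q_\rho(z_0)$ with $\rho^2|F|\le\delta_1$, and that $u$ is $\delta_1$-flat at $z_0$ on the scale $\rho$. Then $u$ is $(\delta_0,\rho/4)$-regular at $z_0$, with the same wave vector.
\end{proposition}

\begin{proof}
Suppose that $\|u-\caW_{\ell_0}\|_{Q_\rho(z_0)}\le\delta$ and $\rho^2|F|\le\delta$, with $\delta$ small. For $Q_s(z)\subset Q_\rho(z_0)$, define
\[
E(z,s)=\min_\ell\|u-\caW_\ell\|_{Q_s(z)}\le\delta,
\]
where the minimum is over all affine phases.

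\emph{Step 1: summing over scales.} Suppose that $Q_S(z)\subset Q_\rho(z_0)$, $\kappa\le1$, and $E(z,s)\le\kappa(s/S)^{7/4}$ for $s_0\le s\le S$. We claim that
\begin{equation}\label{e:tele}
|q(z)-k_0|\le C(\delta+\kappa)/S,\qquad\|u-\caW_{\ell_z}\|_{Q_s(z)}\le C\kappa(s/S)^{7/4}.
\end{equation}
Let $\ell^s$ be a minimizer for $E(z,s)$, with wave vector $k^s$. By Lemma \ref{l:phase}, $|\psi-\ell^s|\le CE(z,s)$ on $Q_{s/2}(z)$, and $|q(z)-k^{s_0}|\le CE(z,s_0)$. Comparing consecutive dyadic scales and summing a geometric series gives
\[
|\ell^s(z)-\psi(z)|+s\,|k^s-q(z)|\le C\kappa(s/S)^{7/4}.
\]
Comparing $\ell^S$ with $\ell_0$ gives $S|k^S-k_0|\le C\delta$. This proves the first claim, and shows that $q(z)$ and all $k^s$ lie within $C/S$ of $k_0$. Hence $s^2|\Omega(k^s)-\Omega(q(z))|\le Cs|k^s-q(z)|$. It follows that $\|\ell^s-\ell_z\|_{Q_s(z)}\le C\kappa(s/S)^{7/4}$, which proves the second claim.

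\emph{Step 2: blow-up.} Let $d(z)$ be the largest $s$ with $Q_s(z)\subset Q_\rho(z_0)$. We claim that, for small $\delta$,
\begin{equation}\label{e:claim}
\mathfrak E:=\sup\big\{(d(z)/s)^{7/4}E(z,s):\ s_0\le s\le d(z)\big\}\le C\delta .
\end{equation}
The proposition then follows from Step 1 with $S=\rho/4$.

If the claim fails, there are examples with $\delta_n\to0$ and $\mathfrak E_n/\delta_n\to\infty$. We may assume that the matrices $B_n$ and the reference wave vectors $k_n$ converge. Choose $(z_n,s_n)$ realizing at least half of $\mathfrak E_n$, and translate so that $z_n=0$. Set $\kappa_n=E(0,s_n)\le\delta_n$ and $d_n=d(0)$. Then $d_n/s_n\to\infty$, and
\begin{equation}\label{e:Fsmall}
s_n^2\|F_n\|_\infty/\kappa_n\le(\delta_n/\kappa_n)(s_n/d_n)^2\le2\delta_n/\mathfrak E_n\to0 .
\end{equation}
For $z\in Q_{d_n/2}(0)$ we have $d(z)\ge d_n/2$, so that $E(z,s)\le8\kappa_n(s/s_n)^{7/4}$ for $s_0\le s\le d_n/2$. Let $S_n=\min\{d_n/2,\,s_n\kappa_n^{-1/4}\}$. Then $S_n/s_n\to\infty$ and $\kappa_n(S_n/s_n)^{7/4}\to0$. Step 1 gives, uniformly in $z\in Q_{d_n/2}(0)$,
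\begin{equation}\label{e:grow}
S_n|q_n(z)-k_n|\to0,\qquad\|u_n-\caW_{\ell_z}\|_{Q_s(z)}\le C\kappa_n(s/s_n)^{7/4}\quad\text{for }s_0\le s\le S_n .
\end{equation}
Let $\ell_n$ be the affine phase $\ell_z$ of $u_n$ at $z=0$. We will modify $\ell_n$ to show that $E(0,s_n)=o(\kappa_n)$, contradicting the definition of $\kappa_n$. After passing to a subsequence, there are two cases.

\emph{Bounded $s_n$.} By \eqref{e:Fsmall}, \eqref{e:grow}, and interior estimates, a subsequence of $(u_n-\caW_{\ell_n})/\kappa_n$ converges locally uniformly on $\{t\le0\}$. The limit solves \eqref{e:linwt} and satisfies the growth bound of Lemma \ref{l:liou}, so it equals $\sum b_jH_j$. Changing the parameters $(\xi_0,k)$ of $\ell_n$ by $\kappa_n(b_0,b_1,b_2)$ gives $E(0,s_n)=o(\kappa_n)$.

\emph{The case $s_n\to\infty$.} For each $J$ and large $n$, the solution $u_n$ is $(C\kappa_n,s_n)$-regular at every point of $Q_{Js_n}(0)$. Estimate \eqref{e:hol}, applied on the scale $S_n$, provides the bounds required in Lemma \ref{l:lim}. A subsequence of the rescaled functions $(\psi_n-\ell_n)/\kappa_n$ thus converges locally uniformly on $\{\tilde t\le0\}$, and the limit satisfies
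\[
\partial_{\tilde t}\varphi=A:\nabla^2\varphi,\qquad|\varphi|\le C(1+|y|+|\tilde t|^{1/2})^{7/4}.
\]
Interior estimates for the heat equation force $\varphi=b_0+b\cdot y$. Change the parameters of $\ell_n$ by $\kappa_n(b_0,b/s_n)$, and call the result $\ell_n'$, with wave vector $k_n'$. This changes $\Omega$ by $o(\kappa_n/s_n^2)$. On $Q_{s_n}(0)$ we therefore have
\[
\psi_n-\ell_n'=o(\kappa_n),\qquad q_n-k_n'=\caO(\kappa_n/s_n).
\]
By \eqref{e:slave}, $u_n-\caW_{\ell_n'}=o(\kappa_n)$ there.
\end{proof}

\begin{remark}\label{r:frame}
There is $\delta_2>0$ with the following property. If $u$ is $\delta_1/2$-flat on the scale $\rho\ge1$ with wave vector $k_0$, and $\rho|k_0'-k_0|\le\delta_2$, then $u$ is $\delta_1$-flat on every scale $\rho'\le3\rho/4$ with wave vector $k_0'$. Indeed, the new cylinder is contained in the old one, and the affine phase changes by $\caO(\delta_2)$ on it.
\end{remark}

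Drift over distances of order one produces phase deviations that are bounded but not small. The next lemma recovers flatness from such a bound.

\begin{lemma}\label{l:large}
For every $\Lambda>0$ and every sufficiently small $\theta>0$, depending on $\Lambda$, the following holds for all sufficiently large $\rho$. Let $u$ solve \eqref{e:F} on $Q_{2\rho}(z_0)$ with $\rho^2|F|\le1$. Suppose that $u$ is $\delta_1$-flat on the scale $\theta\rho$, with wave vector $k_0$, at every point of $Q_\rho(z_0)$. Suppose also that $|\psi-\ell|\le\Lambda$ on $Q_\rho(z_0)$ for an affine phase $\ell$ with wave vector $k_0$. Then $u$ is $\delta_1/4$-flat at $z_0$ on the scale $2\theta\rho$.
\end{lemma}

\begin{proof}
We use the interior H\"older estimate for equations with quadratic growth in the gradient \cite[Ch.~V, Theorem 1.1]{LSU}. If $\varphi$ is a weak solution on the unit parabolic cylinder with
\begin{equation}\label{e:LSU}
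|\varphi|\le\Lambda,\qquad|\varphi_t-A:\nabla^2\varphi|\le C(1+|\nabla\varphi|^2),
\end{equation}
then its oscillation on the cylinder of radius $2\theta\le1/2$ is at most $C'\theta^{\alpha}$. The constants $C',\alpha>0$ depend only on $\Lambda$, $C$, and the ellipticity of $A$.

Fix $\theta$ with $\theta^2\le\delta_1$, and consider counterexamples with $\rho_n\to\infty$. By Proposition \ref{p:reg}, Lemma \ref{l:lim} applies with $S_n=\theta\rho_n/4$ and $\kappa_n=\delta_0$. Rescaled to the unit cylinder, a subsequence of $\psi_n-\ell_n$ converges uniformly to a solution of \eqref{e:LSU}, with $C$ independent of $\theta$. Moreover, $u_n-W(\psi_n;k_n)\to0$ by \eqref{e:reg} and \eqref{e:slave}. Hence $u_n$ is $(CC'\theta^\alpha+o(1))$-flat on the scale $2\theta\rho_n$. For small $\theta$ this is a contradiction.
\end{proof}

\subsection{Comparison with outgoing phases}\label{s:4.3}

A smooth $\T$-valued function $\Psi$, defined for large $r$, is called \emph{outgoing} if $\Psi_t$ is constant, $\nabla\Psi\in\caK_0$, and
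\begin{equation}\label{e:outg}
\begin{gathered}
c(\nabla\Psi)\cdot x/r\ge\tfrac34\cg,\qquad r|\nabla^2\Psi|+r^2|\nabla^3\Psi|\le C_\Psi,\\
|\nabla^2\Psi\,c(\nabla\Psi)|+\big|\Psi_t+\omega(\nabla\Psi)-A(\nabla\Psi):\nabla^2\Psi\big|\le C_\Psi r^{-3/2}.
\end{gathered}
\end{equation}
The phase $\Psi_*$ is outgoing for $B=0$, since its logarithmic term cancels the curvature term $k_*d_\perp/r$. So are its shifts $\Psi_Y:=(\Psi_*)_Y$, uniformly for bounded $Y$.

Let $\ell$ be the affine phase with $\ell(z)=\Psi(z)$ and wave vector $k_0=\nabla\Psi(x)$. There is $\theta_0\in(0,1)$ such that, for large $r$ and $\rho\le2\theta_0\sqrt r$, the cylinder $Q_\rho(z)$ lies in $\{3r/4\le|x'|\le2r\}$, and
\begin{equation}\label{e:tan}
|\Psi-\ell|+\rho\,|\nabla\Psi-k_0|\le C\rho^2/r\qquad\text{on }Q_\rho(z).
\end{equation}
To see this, note that the derivative of $\nabla\Psi$ along the axis of the cylinder is $\caO(r^{-3/2}+|\nabla\Psi-k_0|/r)$. Gronwall's inequality and the bound on $\nabla^2\Psi$ give the estimate for $\nabla\Psi$. The estimate for $\Psi-\ell$ then follows from
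\[
(\partial_t+c\cdot\nabla)(\Psi-\ell)=\Psi_t+\omega(\nabla\Psi)-\big(\Omega(\nabla\Psi)-\Omega(k_0)\big)=\caO(1/r).
\]

\begin{proposition}\label{p:comp}
There are $C_*,\mu_0>0$, depending only on the wave trains, with the following property. Fix $\gamma\in(0,1/24]$, $\theta_1\in(0,1)$, $C_F$, and $C_\Psi$. Let $R$ be sufficiently large, let $0\le\beta\le1/R$, and set $\caD=\{r\ge R,\ t_0\le t\le t_1\}$. Assume that
\begin{enumerate}
\item[(a)] $\Psi$ is outgoing on $r\ge R$, and at every point of $\caD$ the solution $u$ is $(\delta_0,S)$-regular with wave vector $\nabla\Psi$ and $S=\theta_1\min\{r,1/\beta\}^{1/2}$;
\item[(b)] $|F|\le\beta+C_Fr^{-1-2\gamma}$ in $\caD$;
\item[(c)] $\psi-\Psi$ has a bounded continuous lift $\varphi:\caD\to\R$.
\end{enumerate}
Let $b=b_0+\mu r+\mu't$, where $0\le\mu\le\mu_0$ and $\mu'+\cg\mu/4\ge C_*\beta$. If $|\varphi|\le b$ at the points of $\caD$ with $t=t_0$ or $r\le2R$, then
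\[
|\varphi|\le b+2R^{-\gamma}\qquad\text{in }\caD .
\]
\end{proposition}

\begin{proof}
We prove the upper bound; the lower bound is proved in the same way. For small $\mu_1>0$, set
\[
\tilde b=b+R^{-\gamma}-r^{-\gamma}+\mu_1r .
\]
This function is increasing and concave in $r$, and $\varphi-\tilde b$ attains its maximum over $\caD$ at some point $z$. It suffices to show that the maximum is at most $R^{-\gamma}$, and then let $\mu_1\to0$. We may assume that $r>2R$ at $z$. Put $k_0=\nabla\Psi(x)$ and $\tau=S^{2/3}$, and note that $S^2\le r$. Constants $C'$ may depend on $C_\Psi$, $C_F$, and $\theta_1$, while constants $C$ do not.

Suppose first that $t-t_0\le2\tau$, and let $z'=(x-c(t-t_0),t_0)$. By \eqref{e:hol} and Taylor's formula, both $\psi(z')-\psi(z)$ and $\Psi(z')-\Psi(z)$ equal $(t-t_0)\Omega(k_0)+\caO(S^{-7/6})$. Also $\tilde b(z')\le\tilde b(z)$, because $|x'|\le r-\cg(t-t_0)/2$. Hence
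\[
(\varphi-\tilde b)(z)\le C'S^{-7/6}\le R^{-\gamma}.
\]

We now rule out $t-t_0>2\tau$. Taylor's formula and \eqref{e:outg} give
\[
\Big|\frac{(\Psi-\caA\Psi)(z)}\tau+\Omega(k_0)\Big|\le C'\big(\tau r^{-3/2}+\tau^2r^{-2}+S^{-3}\big)\le C'S^{-7/3}.
\]
Together with Lemma \ref{l:eik}, this yields
\begin{equation}\label{e:upper}
\tau^{-1}|(\varphi-\caA\varphi)(z)|\le C|q(z)-k_0|^2+C\beta+C'\big(S^{-13/6}+r^{-1-2\gamma}\big).
\end{equation}
At a general point the quadratic term is only $\caO(S^{-2})$, which is not integrable along rays. At the maximum it is much smaller. For unit vectors $h$, maximality and \eqref{e:hol} give
\[
(q(z)-k_0)\cdot h-C'S^{-7/4}\le\varphi(x+h,t)-\varphi(x,t)\le\tilde b_r(z),
\]
so that $|q(z)-k_0|\le\tilde b_r+C'S^{-7/4}$.

Next, $\caA r\le|x-c\tau|+C\sqrt\tau\le r-\cg\tau/2$ for large $R$. Since $\caA$ averages over points of $\caD$, maximality and concavity imply
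\[
\tau^{-1}(\varphi-\caA\varphi)(z)\ge\tau^{-1}(\tilde b-\caA\tilde b)(z)\ge\mu'+\tfrac12\cg\tilde b_r .
\]
For small $\mu_0,\mu_1$ and large $R$, the term $C\tilde b_r^2$ arising in \eqref{e:upper} is at most $\cg\tilde b_r/4$. Using $\tilde b_r\ge\mu+\gamma r^{-1-\gamma}$, we obtain
\[
C_*\beta+\tfrac14\cg\gamma\,r^{-1-\gamma}\le C\beta+C'\big(\beta^{13/12}+r^{-13/12}+r^{-1-2\gamma}\big).
\]
With $C_*=C+1$, this is impossible for large $R$.
\end{proof}

\section{Tracking the core --- proof of the drift law}\label{s:5}

We cut off $g$ for large $(u,\nabla u)$, so that it is bounded and globally Lipschitz and solutions are global. We will obtain $|u|\le\sup|U|+1$. Once $|\eps g|\le1$, parabolic estimates then bound $\nabla u$ independently of the cutoff, so a sufficiently distant cutoff is inactive.

For $0\le t\le1$ we have $u-U=\caO(\eps)$ uniformly. We multiply this difference by a smooth function of $t$ that vanishes near $t=0$ and equals one for $t\ge1$, and set $u=U$ for $t\le0$. The modified function solves \eqref{e:F} for all $t\in\R$, with
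\[
B=0,\qquad|F|\le\beta:=C\eps,\qquad F=\eps g\ \text{ for }t\ge1 .
\]

Choose $T_1\ge2$ so that the bound in Proposition \ref{p:lin} is at most $1/8$ for $t-t'=T_1$. Set $t^m=mT_1$, $Y^0=0$, and
\[
Y^{m+1}=Y^m+\langle Z_{Y^m},u-U_{Y^m}\rangle\big|_{t=t^{m+1}} .
\]
Let $\bar Y(t)=Y^m$ on $(t^m,t^{m+1}]$, and $\bar Y=0$ for $t\le0$. With $\rho(x)=\theta_0\min\{r,1/\beta\}^{1/2}$, consider the following two statements for $t\le t_1$, where $0\le t_1\le L/\eps$:
\begin{enumerate}
\item[(B1)] $|u-U_{\bar Y(t)}|\le\delta_3$ for $r\le\eps^{-1/4}$;
\item[(B2)] at every point with $r\ge R$, $u$ is $\delta_1/2$-flat on the scale $2\theta\rho(x)$, with wave vector $\nabla\Psi_*(x)$.
\end{enumerate}
The constants are chosen in the order $\delta_3,\Lambda,\theta,R,\eps_0$, with $\Lambda$ introduced below. Constants $C$ in this section do not depend on $L$, $\theta$, or $R$ unless a subscript says so.

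Both statements hold for $t_1=0$, by Hypothesis \ref{h:2} and \eqref{e:tan}. Together they imply $|u|\le\sup|U|+1$. We show that they also imply the same statements with $\delta_3/2$ and $\delta_1/4$, and that the jumps of $\bar Y$ are $\caO(\eps)$. Since $u$ is uniformly continuous up to any finite time, they then hold for $t_1=L/\eps$.

\subsection{Weighted estimates}

On $[t^m,t^{m+1}]$, the function $v=u-U_{Y^m}$ solves the linearization at $U_{Y^m}$ with source $\caN+F$, where $|\caN|\le C\min\{|v|,|v|^2\}$. Let $\|\cdot\|_{(m)}$ be the norm of $X_\eta$ with weight centered at $X^m$, and set $n_m=\|v(t^m)\|_{(m)}$. Gronwall's inequality gives $\|v\|_{(m)}\le C(n_m+\eps)$ on this interval, and so $|Y^{m+1}-Y^m|\le C(n_m+\eps)$.

As long as $|X^m|\le\eps^{-1/4}/2$, statement (B1) and the boundedness of $u$ give $\|\caN\|_{(m)}\le C\delta_3\|v\|_{(m)}+\eps$. At time $t^{m+1}$, the definition of $Y^{m+1}$ gives
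\begin{equation}\label{e:recenter}
u-U_{Y^{m+1}}=(1-\caP_{Y^m})v+\caO(|Y^{m+1}-Y^m|^2),
\end{equation}
where $\caP_{Y^m}$ is the shifted projection. For small $n_m$, moving the center of the weight costs at most a factor of two. Duhamel's formula therefore yields
\[
n_{m+1}\le\big(\tfrac14+C\delta_3+Cn_m\big)n_m+C\eps .
\]
Fix $\delta_3$ small. Since $n_0=0$, induction gives, up to time $t_1$,
\begin{equation}\label{e:core}
\|v\|_{(m)}\le C\eps,\qquad|Y^{m+1}-Y^m|\le C\eps,\qquad|Y^m|\le C(L+1).
\end{equation}
In particular,
\begin{equation}\label{e:near}
|u(x,t')-U_{\bar Y(t)}(x,t')|\le C_{R}\,\eps(1+t-t')\qquad\text{for }r\le5R,\ t'\le t\le t_1 .
\end{equation}

\subsection{Farfield estimates}

By (B2), Remark \ref{r:frame}, and Proposition \ref{p:reg}, the solution is $(\delta_0,\theta\rho/4)$-regular at all points with $r\ge R$ and $t\le t_1$. For large $R$, the wave vector may be taken to be $\nabla\Psi_Y$ for any $|Y|\le C(L+1)$, since $|\nabla\Psi_Y-\nabla\Psi_*|\le C_L/r$. Thus conditions (a) and (b) of Proposition \ref{p:comp} hold for these phases, with $\gamma=1/24$.

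\paragraph{The phase stays bounded.} The function $\psi-\Psi_*$ is small for $t\le0$. Continuing in time gives a real lift $\varphi_*$, which is bounded by uniform continuity. For $R\le r\le2R$, Lemma \ref{l:phase} and \eqref{e:near} show that $\psi-\Psi_{\bar Y(t)}$ is small modulo $2\pi$. By continuity in time, up to the small jumps of $\bar Y$, its lift stays small as well. Hence $|\varphi_*|\le C(L+1)$ there. Proposition \ref{p:comp} with $t_0=0$ and $b=C(L+1)+C_*\beta t$ now gives
\begin{equation}\label{e:Lambda}
|\varphi_*|\le\Lambda:=C(L+1)\qquad\text{for }r\ge R,\ t\le t_1 .
\end{equation}
The constant $\Lambda$ does not depend on $\theta$ or $R$. We enlarge it so that also $|\Psi_{\bar Y}-\Psi_*|\le\Lambda$.

\paragraph{Improving (B2).} For $R\le r\le2R$, estimates \eqref{e:near} and \eqref{e:tan} show that $u$ is flat on the scale $2\theta\rho$, with error at most $C_L(\theta^2+R^{-1/2})+C_R\eps\le\delta_1/4$.

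Let $z_0=(x_0,t)$ with $|x_0|>2R$, and put $\rho=\rho(x_0)$ and $k_0=\nabla\Psi_*(x_0)$. On $Q_\rho(z_0)$ we have $\frac34\rho^2\le\rho(x)^2\le2\rho^2$ and $\rho|\nabla\Psi_*-k_0|\le C$. For small $\theta$, (B2) and Remark \ref{r:frame} therefore show that $u$ is $\delta_1$-flat on the scale $\theta\rho$, with wave vector $k_0$, throughout $Q_\rho(z_0)$. By \eqref{e:Lambda} and \eqref{e:tan}, $\psi$ stays within $\Lambda+C$ of an affine phase with wave vector $k_0$. Also $\rho^2|F|\le1$. Choosing first $\theta$ and then $R$ according to Lemma \ref{l:large}, we obtain (B2) with $\delta_1/4$.

\paragraph{Improving (B1).} For $r\le2R$ we use \eqref{e:near}. For larger $r$, fix $t_2\le t_1$ and apply Proposition \ref{p:comp} to $\Psi=\Psi_{\bar Y(t_2)}$ on the interval $[t_0,t_2]$, with
\[
b=R^{-\gamma}+\sqrt\eps\,\Big(r+\frac{\cg}8(t_2-t)\Big),\qquad t_0=t_2-\frac{16\Lambda}{\cg\sqrt\eps}.
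\]
The condition on $\mu,\mu'$ reads $\cg\sqrt\eps/8\ge C_*\beta$ and holds for small $\eps$. At $t=t_0$ we have $|\varphi|\le2\Lambda\le b$. For $R\le r\le2R$, estimate \eqref{e:near} gives $|\varphi|\le C_L/R+C_R\sqrt\eps\le b$. Hence
\[
|\psi-\Psi_{\bar Y(t_2)}|\le3R^{-\gamma}+\eps^{1/4}\qquad\text{for }t=t_2,\ R\le r\le\eps^{-1/4}.
\]
By \eqref{e:reg}, \eqref{e:slave}, and Hypothesis \ref{h:2}, this gives (B1) with $\delta_3/2$, once $R$ is large and $\eps$ is small.

All of these estimates thus hold up to $t=L/\eps$. In particular, \eqref{e:mainfar} follows from \eqref{e:reg}, \eqref{e:slave}, and \eqref{e:Lambda}.

\subsection{The equations of motion}

By \eqref{e:recenter} and \eqref{e:core}, $\langle Z_{Y^m},u-U_{Y^m}\rangle=\caO(\eps^2)$ at $t=t^m$. Since $Z$ solves the adjoint equation,
\[
Y^{m+1}-Y^m=\int_{t^m}^{t^{m+1}}\langle Z_{Y^m},\caN+F\rangle\,\rmd t+\caO(\eps^2).
\]
The term with $\caN$ is $\caO(\eps^2)$, because $Z$ is integrable against $\rme^{2\eta|x|}$. For $m\ge1$, interior estimates and \eqref{e:core} give $\|\nabla v\|_{(m)}\le C\eps$. We may therefore evaluate $g$ at $U_{Y^m}$, and find
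\[
Y^{m+1}-Y^m=\eps\int_{t^m}^{t^{m+1}}\caG(t,Y^m)\,\rmd t+\caO(\eps^2),\qquad Y^1=\caO(\eps).
\]
The function $\caG$ is bounded and uniformly Lipschitz in $Y$. The solution of \eqref{e:ode} thus satisfies the same recursion, and the discrete Gronwall inequality gives $|\bar Y(t)-Y(t)|\le C_L\eps$. Together with \eqref{e:core}, this proves \eqref{e:main} and Theorem \ref{t:drift}.\qed

\section{Farfield ansatz and fixed point scheme}\label{s:6}

In coordinates centered at the spiral, both parts of Theorem \ref{t:pin} ask for a time-periodic solution of
\begin{equation}\label{e:per}
u_t=D\Delta u+B\cdot\nabla u+f(u)+\eps g_0(x+X,u).
\end{equation}
We let $X$ vary in a bounded set and treat $p=(p_0,B)$ as a small parameter, with frequency $\omega_p=(1-p_0)\omega_*$ and period $T_p=T/(1-p_0)$. We may assume that $\gamma\le1/24$. The proof has three steps:
\begin{enumerate}
\item construct an approximate solution $U_p$ with the correct farfield phase;
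\item remove the three neutral directions with compactly supported dummy corrections, as in \cite{SW}, and solve the corrected problem by iteration;
\item choose the parameters so that the corrections vanish.
\end{enumerate}

\subsection{The modulation ansatz}

Since $\cg>0$, the level set $\{k:\omega(k)=\omega_p\}$ is a smooth, strictly convex curve close to the circle $|k|=k_*$, with outer normal in the direction of $c(k)$. Its support function $h$ is smooth for $x\ne0$ and homogeneous of degree one. It satisfies
\[
\omega(\nabla h)=\omega_p,\qquad c(\nabla h)=|c(\nabla h)|\,x/r,\qquad\nabla^2h\,c(\nabla h)=0 .
\]
Define
\begin{equation}\label{e:Psip}
\Psi_p=h(x)+a(\vartheta)\log r+\vartheta-\omega_pt,\qquad a(\vartheta)=\frac{r\,A(\nabla h):\nabla^2h}{|c(\nabla h)|}.
\end{equation}
Then $\nabla\Psi_p=\nabla h+\caO(r^{-1}\log r)$. Because $c(\nabla h)$ is radial,
\[
\partial_t\Psi_p+\omega(\nabla\Psi_p)=|c(\nabla h)|\,a/r+\caO(r^{-2}\log^2r)=A(\nabla\Psi_p):\nabla^2\Psi_p+\caO(r^{-2}\log^2r).
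\]
Hence $\Psi_p$ is outgoing, uniformly in small $p$. At $p=0$ it equals $\Psi_*$.

Let $U_p^\infty=W(\Psi_p;\nabla\Psi_p)$, and let $\chi$ be a cutoff function equal to one on a large fixed disk. With $t'=(1-p_0)t$, set
\[
U_p(x,t)=U(x,t')+(1-\chi(x))\big(U_p^\infty(x,t)-U_0^\infty(x,t')\big).
\]
This function has period $T_p$. Its residual $\caR_p=\partial_tU_p-D\Delta U_p-B\cdot\nabla U_p-f(U_p)$ satisfies
\begin{align}
|U_p(x,t)-U(x,t')|+|\caR_p|&\le C|p|(1+r),\label{e:res1}\\
|U_p-U_p^\infty|+|\caR_p|&\le C/r\qquad\text{for large }r.\label{e:res2}
\end{align}
For \eqref{e:res1}, note that in the variables $(x,t')$, the function $\partial_pU_p$ and its derivatives are $\caO(1+r)$. For \eqref{e:res2}, note that the residual of $U_p^\infty$ and its derivatives are $\caO(1/r)$. By Hypothesis \ref{h:2} and interior estimates, the same then holds for $U-U_0^\infty$.

\subsection{Solving with dummy corrections}

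Choose $\phi_j\in C_0^\infty$ with $\langle Z_i(0),\phi_j\rangle=\delta_{ij}$, and set $\caQ=1-\sum_j\phi_j\langle Z_j(0),\cdot\rangle$. This is a projection onto $\ker\caP(0)$. Hence
\[
(\caQ\Phi(T,0))^n=\Phi(T,0)^{n-1}\caQ\Phi(T,0)
\]
tends to zero in norm as $n\to\infty$.

\begin{lemma}\label{l:contr}
There are $n\in\mathbb N$ and $\delta_4>0$ with the following property. Let $|p|\le\delta_4$ and $|\caV-f'(U_p)|\le\delta_4$. Let $v$ solve $v_t=D\Delta v+B\cdot\nabla v+\caV v$ in $X_\eta$, except that $v$ is replaced by $\caQ v$ at the times $T_p,2T_p,\dots$. Then $\|v(nT_p+)\|_\eta\le\frac12\|v(0+)\|_\eta$.
\end{lemma}

\begin{proof}
Choose $n$ so that $\|(\caQ\Phi(T,0))^n\|\le1/4$ and the bound in Lemma \ref{l:out} is at most $1/4$ for $t_*=nT$. If no $\delta_4$ exists, there are examples with $\delta_4\to0$, $\|v_i(0+)\|_\eta=1$, and points $x_i$ at which $\rme^{-\eta|x_i|}|v_i(x_i,nT_{p_i}+)|\ge1/2$. The norms $\|v_i(t)\|_\eta$ are uniformly bounded on these time intervals.

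If $|x_i|\to\infty$ along a subsequence, then \eqref{e:res2} allows us to apply Lemma \ref{l:out} to a further subsequence. This is a contradiction.

If $x_i$ is bounded, we compare $v_i$ with the solution for $p=0$ and $\caV=f'(U)$ that has the same initial value. The coefficients converge boundedly and locally uniformly. By Duhamel's formula and Gaussian bounds, the difference at the end of the first period tends to zero locally uniformly. By dominated convergence, $\caQ$ preserves this property, and we may repeat the argument $n$ times. This contradicts the choice of $n$.
\end{proof}

Now let $u=U_p$ for $t\le0$. For $t>0$, let $u$ solve \eqref{e:per}, except that $u$ is replaced by $U_p+\caQ(u-U_p)$ at the times $T_p,2T_p,\dots$. These replacements change $u$ only in a fixed disk. Outside this disk, $u$ solves \eqref{e:F} with $F=\caR_p$ for $t<0$ and $F=\eps g_0$ for $t>0$.

\begin{lemma}\label{l:bound}
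Let $\delta>0$ be small. If $|p|+\eps$ is sufficiently small, then for all $t\ge0$,
\[
\sup_x|u-U_p|\le\delta,\qquad\|u-U_p\|_\eta\le C(|p|+\eps).
\]
\end{lemma}

\begin{proof}
Suppose that the first bound holds for $t\le t_1$. Then $u-U_p$ solves a problem as in Lemma \ref{l:contr}, with the additional source $\eps g_0-\caR_p$. By \eqref{e:res1} and Duhamel's formula, the second bound holds for $t\le t_1$.

Fix $\theta$ small. By \eqref{e:res2} and \eqref{e:tan}, $u$ is $\delta_1$-flat on the scale $\theta\sqrt r$, with wave vector $\nabla\Psi_p$, at all points with $r\ge R$ and $t\le t_1$. Since $|F|\le C/r$, Proposition \ref{p:reg} shows that $u$ is $(\delta_0,\theta\sqrt r/4)$-regular there. By Lemma \ref{l:phase}, $\psi-\Psi_p$ has a small lift $\varphi$, and
\[
|\varphi|\le b_0:=C/R+C_R(|p|+\eps)\qquad\text{if }t=0\text{ or }r\le2R .
\]
Proposition \ref{p:comp} with $\beta=\mu=\mu'=0$ gives $|\varphi|\le b_0+2R^{-\gamma}$ for all $r\ge R$.

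Choose $R$ large and then $|p|+\eps$ small, independently of $t_1$. By \eqref{e:reg}, \eqref{e:slave}, and \eqref{e:res2}, we get $|u-U_p|\le\delta/2$ for $r\ge R$. The weighted bound gives the same for $r\le R$. Since $u$ is continuous in time in the supremum norm, apart from jumps of size $\caO(|p|+\eps)$, both bounds extend to all $t$.
\end{proof}

The difference $u(\cdot,t+T_p)-u(\cdot,t)$ solves a homogeneous problem as in Lemma \ref{l:contr}. Hence $u(\cdot,t+mT_p)$ converges geometrically in $X_\eta$ as $m\to\infty$, uniformly in the parameters. The limit $\bar u$ has period $T_p$, obeys the bounds of Lemma \ref{l:bound}, and solves \eqref{e:per} apart from the jumps
\[
\bar u(T_p-)-\bar u(0+)=\sum_j\alpha_j\phi_j,\qquad\alpha=\big\langle Z(0),\bar u(T_p-)-U_p(0)\big\rangle\in\R^3 .
\]
Each iterate is bounded and depends continuously on $(p,X)$, locally uniformly in $x$. As a uniform limit of continuous functions, $\alpha$ is continuous in $(p,X)$.

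\subsection{Finding frequency, position, and velocity --- conclusion of proof}

It remains to solve $\alpha=0$. In the time variable $t'$, the function $v=\bar u-U$ satisfies $\|v\|_\eta\le C(|p|+\eps)$ and
\[
\begin{aligned}
\partial_{t'}v-D\Delta v-f'(U)v={}&-p_0V_0+B\cdot\nabla U+\eps g_0(\cdot+X,U)\\
&+p_0\partial_{t'}v+B\cdot\nabla v+\caO(|v|^2+\eps|v|).
\end{aligned}
\]
We pair this equation with $Z_j$ and integrate over $0<t'<T$. The left-hand side gives $\alpha_j$. After integration by parts, the second line contributes $\caO((|p|+\eps)^2)$.

Now set $p_0=\eps y_0$ and $B_j=\eps B_j^0+\eps y_j\,\mathrm{Id}$ for $j=1,2$, with $y=(y_0,y_1,y_2)$ bounded. The second term in $B_j$ corresponds to a frame moving with velocity $\eps(y_1,y_2)$. By the normalization in \eqref{e:adj},
\begin{equation}\label{e:red}
\frac{\alpha_j}{\eps T}=M_j(X)-y_j+\caO(\eps),\qquad j=0,1,2,
\end{equation}
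uniformly for bounded $(y,X)$.

For part (i), take $y_1=y_2=0$. The map $(y_0,X)\mapsto(M_0(X)-y_0,\underline M(X))$ has nonzero degree on $I\times O$ for a large interval $I$. By \eqref{e:red}, so does $\alpha$ for small $\eps$, and thus $\alpha$ has a zero. For part (ii), take $X=0$ and apply the same argument to the three variables $y$.

At a zero of $\alpha$, the function $u_\eps=\bar u$ is a periodic solution of \eqref{e:per}, and \eqref{e:red} gives the stated expansions. As in the proof of Lemma \ref{l:bound}, $u_\eps$ is $(\delta_0,\theta\sqrt r/4)$-regular for large $r$, and $\psi-\Psi_p$ has a bounded lift. Now \eqref{e:pinfar} follows from \eqref{e:reg} and \eqref{e:slave}. This proves Theorem \ref{t:pin}.\qed

\section{Discussion}

Response functions describe the motion of a spiral correctly because the far field, however much its phase changes, remains close to wave trains that transport outward. The proof of this fact uses only the dispersion relation and the three pseudo-caloric polynomials, which are tangent to the family of exact wave trains and can be absorbed into it on every scale.

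The results have three limitations. First, existence and spectral stability of the unperturbed spiral are assumed, and we have not verified them for a particular reaction term. Second, Theorem \ref{t:pin} makes no claim about uniqueness or asymptotic stability. Theorem \ref{t:drift} and averaging do show that, for small $\eps$, a spiral starting in the basin of a stable zero of $\underline M$ enters any prescribed neighborhood of that zero in a time of order $1/\eps$.

Third, the drift law is proved on the time scale $1/\eps$. To follow the capture of a free spiral for all time, one would have to control the interface between the waves emitted before and after capture. Their wavenumbers generally differ, so this interface may be a weak shock, at which the scale of flatness no longer grows with $r$. We expect similar shocks to be the main difficulty in justifying Keener's law \cite{Kee} for curved scroll-wave filaments in three dimensions.

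\begin{thebibliography}{99}\small
\bibitem{ADM} K.~I. Agladze, V.~A. Davydov, and A.~S. Mikhailov. Observation of a helical-wave resonance in an excitable distributed medium. \emph{JETP Lett.} 45 (1987).
\bibitem{AdR} J. Alexopoulos and B. de Rijk. Nonlinear dynamics of reaction-diffusion wave trains under large and fully nonlocalized modulations. arXiv:2508.08637.
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{Bar} D. Barkley. Linear stability analysis of rotating spiral waves in excitable media. \emph{Phys. Rev. Lett.} 68 (1992).
\bibitem{BS} G. Barles and P.~E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4 (1991).
\bibitem{BNSZ} M. Beck, T.~T. Nguyen, B. Sandstede, and K. Zumbrun. Nonlinear stability of source defects in oscillatory media. arXiv:1802.07676.
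\bibitem{BH} V.~N. Biktashev and A.~V. Holden. Resonant drift of autowave vortices in two dimensions and the effects of boundaries and inhomogeneities. \emph{Chaos Solitons Fractals} 5 (1995).
\bibitem{BBBF} I.~V. Biktasheva, D. Barkley, V.~N. Biktashev, and A.~J. Foulkes. Computation of the drift velocity of spiral waves using response functions. \emph{Phys. Rev. E} 81 (2010).
\bibitem{BB} I.~V. Biktasheva and V.~N. Biktashev. Wave-particle dualism of spiral waves dynamics. \emph{Phys. Rev. E} 67 (2003).
\bibitem{Dav} J.~M. Davidenko, A.~V. Pertsov, R. Salomonsz, W. Baxter, and J. Jalife. Stationary and drifting spiral waves of excitation in isolated cardiac muscle. \emph{Nature} 355 (1992).
\bibitem{dR} B. de Rijk. Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\mathrm{ub}}$-perturbations. arXiv:2205.04272.
\bibitem{DSSS} A. Doelman, B. Sandstede, A. Scheel, and G. Schneider. The dynamics of modulated wave trains. \emph{Mem. Amer. Math. Soc.} 199 (2009).
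\bibitem{Kee} J.~P. Keener. The dynamics of three-dimensional scroll waves in excitable media. \emph{Physica D} 31 (1988).
\bibitem{LSU} O.~A. Lady\v zenskaja, V.~A. Solonnikov, and N.~N. Ural'ceva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., 1968.
\bibitem{LW} V.~G. LeBlanc and C. Wulff. Translational symmetry-breaking for spiral waves. \emph{J. Nonlinear Sci.} 10 (2000).
\bibitem{PW} R.~L. Pego and M.~I. Weinstein. Asymptotic stability of solitary waves. \emph{Comm. Math. Phys.} 164 (1994).
\bibitem{SS} B. Sandstede and A. Scheel. Spiral waves: linear and nonlinear theory. \emph{Mem. Amer. Math. Soc.} 285 (2023); arXiv:2002.10352.
\bibitem{SSW} B. Sandstede, A. Scheel, and C. Wulff. Dynamics of spiral waves on unbounded domains using center-manifold reductions. \emph{J. Differential Equations} 141 (1997).
\bibitem{Sav} O. Savin. Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations} 32 (2007).
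\bibitem{SW} A. Scheel and Q. Wu. Pinning and dipole asymptotics of locally deformed striped phases. arXiv preprint, May 2024.
\bibitem{Sch} G. Schneider. Diffusive stability of spatial periodic solutions of the Swift--Hohenberg equation. \emph{Comm. Math. Phys.} 178 (1996).
\bibitem{Sim} L. Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{SSM} O. Steinbock, J. Sch\"utze, and S.~C. M\"uller. Electric-field-induced drift and deformation of spiral waves in an excitable medium. \emph{Phys. Rev. Lett.} 68 (1992).
\end{thebibliography}

\end{document}
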